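\documentclass[11pt,twoside]{article}

\usepackage{amsfonts,amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\def\F{\mathbb{F}}
\def\K{\mathbb{K}}
\def\LL{\mathbb{L}}
\def\G{\Gamma}
\def\om{\omega}
\def\eps{\varepsilon}
\def\ba{\mathbf{a}}
\def\bx{\mathbf{x}}
\def\le{\leqslant}
\def\ge{\geqslant}

\title{Multiplicative subgroups are not polynomial images\\ of Cartesian products}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{center}
Annotation.
\end{center}

{\it \small
Let $\G\subset \F_p^*$ be a subgroup of index $k\ge 2$, and let $P(x,y)$ be a polynomial of degree $D$ which is not of the form $f(x)g(y)h(x,y)^k$. We show that $\G\neq P(A,B)$ whenever $|A|,|B|\ge CD^{26}$, where $C$ is an absolute constant. If the order and the index of $\G$ are large in terms of $D$, then it suffices that $|A|>2\deg_x P$ and $|B|>2\deg_y P$, and these thresholds are sharp. Both results come from the bound $|A|\le |B|^{o(1)}(1+|\G|/|B|^2)$ for sets with $P(A,B)\subseteq \G$.
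}

\section{Introduction}

For a polynomial $P\in \F_p[x,y]$ and sets $A,B\subseteq \F_p$ put
$$
P(A,B):=\{P(a,b) ~:~ a\in A,\ b\in B\}\,.
$$
A multiplicative subgroup $\G$ has this form for $P=xy$, and it is natural to ask whether an essentially different polynomial can represent it. For $P=x+y$ this is the problem of additive irreducibility of subgroups, which goes back to S\'ark\"ozy \cite{Sarkozy}, see also \cite{Shparlinski}. Shkredov \cite{Shkredov} proved that $\G\neq A+B$ if $|A|,|B|>1$ and $C(\eps)\le |\G|\le p^{2/3-\eps}$. Hanson and Petridis \cite{HP} showed that $A+B\subseteq \G$ implies $|A||B|\le |\G|$ for every proper subgroup. Analysing the case of equality, Kalmynin \cite{Kalmynin} settled S\'ark\"ozy's conjecture on quadratic residues, and Rudnev and Tyrrell \cite{RT} obtained the following final answer (another proof is in \cite{CYY}).

\begin{theorem}[Rudnev--Tyrrell]\label{t:RT}
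If a proper subgroup $\G\subset\F_p^*$ equals $A+B$, where $|A|,|B|>1$, then $|\G|=4$.
\end{theorem}

The polynomials $xy+\lambda$, that is, multiplicative decompositions of shifted subgroups, are treated in \cite{Shkredov}, \cite{KYY}, \cite{Yoo}. Much less seems to be known for other polynomials. Aleshina and Vyugin \cite{AV} proved, under some assumptions on $P$ and $\G$, that in a representation $\G=P(A,B)$ both sets have size close to $|\G|^{1/2}$. This remaining case is the difficult one. For sums it is excluded in \cite{Shkredov} by means of the affine symmetries of $x+y$, and in \cite{Kalmynin}, \cite{RT} by means of the exact constant in the Hanson--Petridis inequality. Neither tool is available for a general polynomial.

Let $k$ be the index of $\G$ in $\F_p^*$. We call a polynomial {\it $\G$--special} if it can be written over the algebraic closure of $\F_p$ as
\begin{equation}\label{f:special}
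P(x,y)=f(x)\,g(y)\,h(x,y)^k
\end{equation}
with some polynomials $f,g,h$. For $k>\deg P$ this just means that $P=f(x)g(y)$. Both parts of (\ref{f:special}) do produce representations: $\G=\G\cdot\G$, and $\G$ is the image under $(x+y)^k$ of $\{1,\dots,s\}\times\{0,\dots,p-1-s\}$ for any $1\le s<p$. Our main result says that no other polynomial represents $\G$, whatever the size of $\G$ is.

\begin{theorem}\label{t:main}
There is an absolute constant $C$ with the following property. Let $\G$ be a proper subgroup of $\F_p^*$, and let $P\in\F_p[x,y]$ have degree at most $D$ and be not $\G$--special. Then $\G\neq P(A,B)$ for all $A,B\subseteq\F_p$ with $|A|,|B|\ge CD^{26}$.
\end{theorem}

In a range of subgroups which includes the range of \cite{Shkredov}, we find the optimal condition on the sizes of $A$ and $B$.

\begin{theorem}\label{t:sharp}
Let $P\in\F_p[x,y]$ have degree at most $D$ and be not of the form $f(x)g(y)$. Let $C(D)\le |\G|\le p/C(D)$, where $C(D)$ is sufficiently large. If $\G=P(A,B)$ and $|A|\le|B|$, then all polynomials $P(a,y)$, $a\in A$, are constant multiples of powers of one polynomial, and
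$$
|A|\le 2\deg_x P\,.
$$
\end{theorem}

The last inequality is best possible, see Remark \ref{r:example}. For $P=x+y$ the first assertion forces $|A|=1$, which is Shkredov's theorem.

Both theorems are deduced from an estimate which needs only an inclusion. It is an inequality of Hanson--Petridis type for arbitrary polynomials, with $|B|^{2-o(1)}$ in place of $|B|$.

\begin{theorem}\label{t:bound}
Let $\G$ and $P$ be as in Theorem \ref{t:main}. Suppose that $P(A,B)\subseteq \G\cup\{0\}$ and $|B|\ge D$. Then
\begin{equation}\label{f:bound}
|A|\ll D^{13}\, 2^{40\sqrt{\log |B|}}\left(1+\frac{|\G|}{|B|^2}\right).
\end{equation}
In particular, for fixed $D$ one has $\min\{|A|,|B|\}\le |\G|^{1/3+o(1)}$ as $|\G|\to\infty$.
\end{theorem}

For sums the square--root barrier was crossed very recently in the preprint \cite{Paley}, which bounds the clique number of the Paley graph by $O(p^{2/5})$ and treats the sums $\sum\chi(a+b)$ over sets of size $\gg p^{2/5}$. We do not use that work. The case $r=2$ of Corollary \ref{c:r} below gives the same exponent, so the methods may well overlap there. One expects that $1/3$ can be replaced by any $\eps>0$, but we are not able to prove this, see Remark \ref{r:limit}.

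\bigskip

Let us describe the method, which is a variant of Stepanov's \cite{Stepanov}. Put $d=|\G|$ and consider the functions $(P(a_1,y)\cdots P(a_r,y))^{-d}$, where $a_i\in A$. We look for one differential operator in $y$, depending polynomially on parameters $x_1,\dots,x_r$, which kills each of these functions to a high order at the corresponding point $(a_1,\dots,a_r)$. The inclusion $P(A,B)\subseteq\G$ gives such an operator of unexpectedly small order. Here we combine the binomial expansion and Lagrange interpolation, as in \cite{HP}, with the observation that the powers $(P(x_1,b)\cdots P(x_r,b))^N$ satisfy relations of about the same degree as polynomials in a single variable do. On the other hand, such an operator cannot exist. The classical indicial equation at a root of $P(a_r,y)$ allows us to remove one parameter and to divide the order by a large factor, and after $r$ steps no order is left. The zero estimate needed here is a simple form of Dyson's lemma \cite{Dyson}. As in \cite{GK} and in Lewko's incidence theorem \cite{Lewko}, it is essential that we differentiate polynomials of degree less than $p$.

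\section{Definitions and preliminaries}

Throughout the paper $p$ is a prime, $\K$ is the algebraic closure of $\F_p$, and $\G\subset\F_p^*$ is a subgroup of order $d$ and index $k\ge2$. The polynomial $P$ has total degree at most $D$ and is not $\G$--special. In particular, it depends on both variables. Logarithms are binary, and the constants in $\ll$ are absolute unless a subscript is shown. We write $\partial=\partial/\partial y$ and $\bx=(x_1,\dots,x_s)$. By $\Pi_s(e)$ we denote the space of polynomials from $\K[x_1,\dots,x_s]$ of degree less than $e$ in each variable, so $\dim\Pi_s(e)=e^s$.

We begin with a standard property of Wronskians. Let $\LL$ be a field of characteristic $p$, and let $V\subseteq\LL[x]$ be a $\rho$--dimensional space of polynomials of degree less than $e\le p$. Let $o_0(a)<\dots<o_{\rho-1}(a)$ be the orders of vanishing of its nonzero elements at $a\in\LL$. Then
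\begin{equation}\label{f:Wr}
\sum_{a\in\LL}\ \sum_{i<\rho}\big(o_i(a)-i\big)\le\rho e\,.
\end{equation}
Indeed, take a basis of monic polynomials of distinct degrees. The leading coefficient of its Wronskian is the Vandermonde determinant of these degrees, which is nonzero in $\LL$. The Wronskian has degree at most $\rho e$, and a basis realizing the orders $o_i(a)$ shows that it vanishes at $a$ to order at least $\sum_i(o_i(a)-i)$.

\begin{lemma}\label{l:Dyson}
Let $1\le\mu\le t$ and $2t\le m\le e\le p$ be integers. Let $Q\in\LL[x,y]$ be a nonzero polynomial with $\deg_xQ<e$, $\deg_yQ<t$. Suppose that $Q$ belongs to the ideal $((x-a)^m,(y-\om)^\mu)$ for $n$ points $(a,\om)\in\LL^2$ having distinct abscissas and distinct ordinates. Then $n\le 8et/(m\mu)$.
\end{lemma}

\begin{proof}
Write $Q=\sum_{l=1}^{\rho}F_l(x)H_l(y)$ with minimal $\rho$. Then $\rho\le t$, and the $F_l$ and the $H_l$ are bases of some spaces $V_1$ and $V_2$. Take one of our points $(a,\om)$, and let $s_a$ be the number of orders of $V_2$ at $\om$ which are less than $\mu$. Changing both bases, we can assume that the orders of $H_1,\dots,H_\rho$ at $\om$ increase. Modulo $(y-\om)^\mu$ the first $s_a$ of them are linearly independent and the others vanish. Hence $F_1,\dots,F_{s_a}$ are divisible by $(x-a)^m$. Applying (\ref{f:Wr}) to $V_1$ and to $V_2$, we get
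$$
\sum_a s_a(m-\rho)\le\rho e\,,\qquad \sum_a(\rho-s_a)(\mu-s_a)\le\rho t\,.
$$
We have $m-\rho\ge m/2$ and $\rho/\min\{\rho,\mu\}\le t/\mu$. So, by the first inequality, at most $4et/(m\mu)$ points satisfy $s_a\ge\min\{\rho,\mu\}/2$. By the second one, there are at most $4t/\mu\le4et/(m\mu)$ other points.
\end{proof}

The next lemma is the source of relations of small degree. The point is that the factor $T$ in (\ref{f:span}) is not raised to the power $r$.

\begin{lemma}\label{l:span}
Let $G(\bx,y)=P(x_1,y)\cdots P(x_r,y)$, and let $M\le N$ and $T$ be positive integers with $TM>rDN$. Let $S\subseteq\K[\bx]$ be the linear span of the coefficients of $G^N$, considered as a polynomial in $y$. Then the span $S\cdot\Pi_r(DM)$ of all products satisfies
\begin{equation}\label{f:span}
\dim \big(S\cdot\Pi_r(DM)\big)\le T(2DM)^r\,.
\end{equation}
\end{lemma}

\begin{proof}
Choose distinct $y_1,\dots,y_T\in\K$. Since $\deg_yG^N<TM$, the Chinese remainder theorem shows that $S$ is spanned by the coefficients of $\tau^j$, $j<M$, in the polynomials $G(\bx,y_i+\tau)^N$. Write $G(\bx,y_i+\tau)=G_i(\bx)+\tau H_i(\bx,\tau)$. Then
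$$
G(\bx,y_i+\tau)^N\equiv G_i^{N-M}\sum_{l<M}\binom Nl G_i^{M-l}(\tau H_i)^l \pmod{\tau^M}\,,
$$
and the last sum has degree at most $DM$ in each of $x_1,\dots,x_r$. Thus $S\cdot\Pi_r(DM)$ is contained in $\sum_{i\le T}G_i^{N-M}\,\Pi_r(2DM)$.
\end{proof}

Now we use the fact that $P$ is not $\G$--special.

\begin{lemma}\label{l:roots}
Let $A\subseteq\F_p$ and $|A|\ge4D^2$. Then there are a set $A_*\subseteq A$ with $|A_*|\ge|A|/(2D)$, an integer $1\le\nu\le D$ not divisible by $k$, and distinct elements $\om_a\in\K$, $a\in A_*$, such that $P(a,y)$ has a zero of order exactly $\nu$ at $y=\om_a$.
\end{lemma}

\begin{proof}
Since $P$ is not of the form (\ref{f:special}), we have $P=H^\nu P_1$, where $H\in\K[x,y]$ is irreducible and depends on both variables, $H\nmid P_1$ and $k\nmid\nu$. As $D<|A|\le p$, the derivative $\partial H$ is nonzero, and $H$ is coprime to $P_1\partial H$. By B\'ezout's theorem these two polynomials have at most $D^2$ common zeros. Remove from $A$ the abscissas of these zeros, and also the roots of the leading coefficient of $H$ with respect to $y$. At least $|A|-2D^2\ge|A|/2$ elements remain. For each remaining $a$ choose a root $\om_a$ of $H(a,y)$. It is a simple root and $P_1(a,\om_a)\neq0$, so it has order $\nu$ in $P(a,y)$. Finally, $H(x,\om)$ is a nonzero polynomial for every $\om$, so each value $\om_a$ occurs at most $D$ times. We keep one $a$ for each value.
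\end{proof}

Write $\nu=k\nu_1+\nu_0$, where $1\le\nu_0<k$. Then $\nu d\equiv\nu_0d-\nu_1\pmod p$, and the last number lies between $d-D$ and $p-1-d$. Therefore
\begin{equation}\label{f:exponent}
\nu d\not\equiv j\pmod p\qquad\mbox{for all integers } j \mbox{ with } |j|<d-D\,.
\end{equation}

\bigskip

We turn to the operators mentioned in the introduction. Fix a set $A_*$ as in Lemma \ref{l:roots} and positive integers $r$, $m$, and put
$$
n=|A_*|\,,\qquad \eta=2^{-r-1}\,,\qquad W=6rD\eta^{-2}=24\cdot4^r rD\,.
$$
For $0\le s\le r$ and $\ba=(a_1,\dots,a_s)\in A_*^s$ let
$$
G_\ba(y)=\prod_{i\le s}P(a_i,y)\,,\qquad \varphi_\ba=G_\ba^{-d}\,,\qquad I_\ba=\big((x_1-a_1)^m,\dots,(x_s-a_s)^m\big)\,.
$$
Here $G_\ba$ is a nonzero polynomial of degree at most $rD$. The ideal $I_\ba$ is taken in $\K[\bx]$ or in $\K(y)[\bx]$. Membership in it means that the coefficient of $\prod_i(x_i-a_i)^{u_i}$ is zero whenever all $u_i<m$. Thus a congruence modulo $I_\ba$ can be differentiated in $y$, evaluated at a value of $y$ which is not a pole, or expanded in a Laurent series in $y-\om$. For $s=0$ there is a single empty tuple $\ba$, and $\varphi_\ba=1$, $I_\ba=0$.

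Let $K\le p$ and $e$ be positive integers. An {\it annihilator of type $(s,K,e)$} is a nonzero operator
$$
L=\sum_{j<K}Q_j(\bx,y)\,\partial^j\,,\qquad Q_j\in\K[x_1,\dots,x_s,y]\,,\quad\deg_{x_i}Q_j<e\,,\quad\deg_yQ_j<WK\,,
$$
such that $L\varphi_\ba\in I_\ba$ for all $\ba\in A_*^s$. We also need a local version of this notion. A {\it relation} at a point $\om\in\K$ is a tuple $(Q_0,\dots,Q_{K-1})\in\Pi_s(e)^K$ such that
$$
\sum_{j<K}Q_j(\bx)\,\varphi_\ba^{(j)}(\om)\in I_\ba\qquad\mbox{for all }\ba\in A_*^s\mbox{ with }G_\ba(\om)\neq0\,.
$$
We say that $\om$ is {\it $(s,K,e)$--rich} if the relations at $\om$ form a space of dimension at least $\eta Ke^s$.

\begin{lemma}\label{l:rich}
If at least $W$ points are $(s,K,e)$--rich, then there is an annihilator of type $(s,K,e)$.
\end{lemma}

\begin{proof}
Fix $W$ rich points, and put
$$
J=\lceil\eta K/2\rceil\,,\qquad K'=K-J+1\,,\qquad t=(W-rD)J-rDK\,.
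$$
Then $K'\ge(1-\eta/2)K$ and $t\le WK$. Since $K\le2J/\eta$, we also have $t\ge(W-3rD/\eta)J=(1-\eta/2)WJ$. Consider the operators $L=\sum_{j<K'}Q_j\partial^j$ with $\deg_{x_i}Q_j<e$ and $\deg_yQ_j<t$. They form a space of dimension
$$
K'te^s\ge(1-\eta/2)^2\,WJKe^s>(1-\eta)WJKe^s\,.
$$
For $l<J$ the composition $\partial^l\circ L$ has order less than $K$. We require that for each $l<J$ and each of the fixed points $\om$ the coefficients of $\partial^l\circ L$ at $y=\om$ form a relation at $\om$. This amounts to at most $WJ(1-\eta)Ke^s$ linear conditions, so some $L\neq0$ satisfies them.

Take $\ba\in A_*^s$, and let $F(y)$ be the coefficient of $\prod_i(x_i-a_i)^{u_i}$ in $L\varphi_\ba$, where all $u_i<m$. Then $G_\ba^{d+K}F$ is a polynomial of degree less than $t+r D K=(W-rD)J$. At least $W-rD$ of our points are not roots of $G_\ba$. At each of them $F^{(l)}(\om)=0$ for all $l<J$, and since $J\le p$, this gives a zero of order at least $J$. Hence $F=0$.
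\end{proof}

Finally, we quote a special case of a theorem of Corvaja and Zannier \cite[Theorem 2]{CZ}, applied to the functions $f^d$, $g^d$ on the projective line. It is needed only for Theorem \ref{t:sharp}.

\begin{theorem}\label{t:CZ}
Let $f,g\in\F_p[y]$ be polynomials of degree at most $D<p$ which are multiplicatively independent modulo constants. Then
$$
|\{b\in\F_p~:~f(b)\in\G,\ g(b)\in\G\}|\ll_D d^{2/3}+d^2/p\,.
$$
\end{theorem}

\section{The proof of Theorem \ref{t:bound}}

The heart of the proof is the following lower bound for the order of an annihilator. It does not involve the set $B$.

\begin{proposition}\label{p:descent}
Suppose that there is an annihilator of type $(r,K,e)$, where
\begin{equation}\label{f:cond}
n\ge2W\,,\qquad 2WK\le m\le e\le2^{-r}p\,,\qquad K\le d-D\,.
\end{equation}
Then $nm\le2^{r+6}WeK^{1/r}$.
\end{proposition}

\begin{proof}
Put $\theta=2^{r+6}We/(nm)$, and assume to the contrary that $\theta<K^{-1/r}\le1$. Let $e_s=2^{r-s}e$ and $K_r=K$. For $s=r-1,\dots,0$ we shall construct annihilators of type $(s,K_s,e_s)$ with
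\begin{equation}\label{f:step}
K_{s}-1\le\theta\,(K_{s+1}-1)\,.
\end{equation}
Then $K_0-1\le\theta^r(K-1)<1$, and so $K_0=1$. But an annihilator of type $(0,1,e_0)$ is a nonzero polynomial $Q_0(y)$ with $Q_0\cdot1=0$, which is absurd.

So let $1\le s\le r$, and let $L=\sum_{j\le q}Q_j\partial^j$, $Q_q\neq0$, be an annihilator of type $(s,K_s,e_s)$, where $q<K_s\le K$. Put
$$
\mu=\left\lceil\frac{16We_sK_s}{nm}\right\rceil\,,\qquad K_{s-1}=2\mu-1\,.
$$
Then $K_{s-1}-1<\theta K_s/2$. If $K_s=1$, this gives $K_{s-1}=1$, and if $K_s\ge2$, then $K_s/2\le K_s-1$. In both cases $K_{s-1}-1\le\theta(K_s-1)$, as required in (\ref{f:step}). In particular, $\mu\le K_{s-1}\le K_s$.

Regard $Q_q$ as a polynomial in $x_s,y$ over $\K(x_1,\dots,x_{s-1})$, and apply Lemma \ref{l:Dyson} with $t=WK_s$ to the points $(a,\om_a)$. Since $8e_sWK_s/(m\mu)\le n/2$, for at least $n/2\ge W$ elements $a\in A_*$ one has
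\begin{equation}\label{f:good}
Q_q\notin\big((x_s-a)^m,\,(y-\om_a)^\mu\big)\,.
\end{equation}
In view of Lemma \ref{l:rich}, it remains to show that for each such $a$ the point $\om_a$ is $(s-1,K_{s-1},2e_s)$--rich.

Fix $a$ satisfying (\ref{f:good}), and put $\tau=y-\om_a$. There is $i<m$ such that the coefficient of $(x_s-a)^i$ in $Q_q$ is not divisible by $\tau^\mu$. Let
$$
L_a=\sum_{j\le q}\ \sum_{u\ge0}c_{j,u}\,\tau^u\partial^j\,,\qquad c_{j,u}\in\Pi_{s-1}(e_s)\,,
$$
be the coefficient of $(x_s-a)^i$ in $L$. Because $i<m$, we have
\begin{equation}\label{f:La}
L_a\big(P(a,y)^{-d}\,\varphi_{\ba}\big)\in I_{\ba}\qquad\mbox{for all }\ba\in A_*^{s-1}\,.
\end{equation}
Let $\sigma=\max\{j-u~:~c_{j,u}\neq0\}$. By the choice of $i$ we have $\sigma\ge q-\mu+1$. For any integer $z$ the expression $L_a\tau^z$ equals $E(z)\tau^{z-\sigma}$ plus higher powers of $\tau$, where
$$
E(z)=\sum_{\sigma_+\le j\le q}c_{j,j-\sigma}\,z(z-1)\cdots(z-j+1)\,,\qquad\sigma_+=\max\{\sigma,0\}\,,
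$$
is the indicial polynomial. It is a nonzero polynomial in $z$ over $\K[x_1,\dots,x_{s-1}]$. It is divisible by $z(z-1)\cdots(z-\sigma_++1)$, and the quotient has degree at most $q-\sigma_+\le\mu-1$. Hence $E$ has at most $\mu-1$ roots in $\K$ outside $\{0,1,\dots,K-1\}$.

Put $\lambda=-\nu d$. By (\ref{f:exponent}) and the condition $K\le d-D$, none of the $2\mu-1$ distinct residues $\lambda+l$, $0\le l<K_{s-1}$, belongs to $\{0,1,\dots,K-1\}$. Therefore
\begin{equation}\label{f:nonzero}
E(\lambda+l)\neq0\qquad\mbox{for at least $\mu$ values of $l$ with }0\le l<K_{s-1}\,.
\end{equation}
By Lemma \ref{l:roots} we can write $P(a,y)^{-d}=\tau^\lambda\psi(\tau)$, where $\psi\in\K[[\tau]]$ and $\psi(0)\neq0$. Let $l<K_{s-1}$, and let $F(y)$ be a rational function regular at $\om_a$. As $l<p$, the coefficient of $\tau^{\lambda-\sigma+l}$ in $L_a(\tau^\lambda\psi F)$ has the form
$$
\sum_{j\le l}C_{l,j}\,F^{(j)}(\om_a)\,,\qquad C_{l,l}=\frac{\psi(0)E(\lambda+l)}{l!}\,,
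$$
where the polynomials $C_{l,j}\in\Pi_{s-1}(e_s)$ do not depend on $F$. Taking $F=\varphi_\ba$ with $G_\ba(\om_a)\ne0$ and using (\ref{f:La}), we see that each tuple $(C_{l,0},\dots,C_{l,l},0,\dots,0)$ is a relation at $\om_a$. These tuples form a triangular matrix, so by (\ref{f:nonzero}) at least $\mu$ of them are linearly independent over $\K[x_1,\dots,x_{s-1}]$. Multiplying them by the elements of $\Pi_{s-1}(e_s)$, we obtain a space of relations in $\Pi_{s-1}(2e_s)^{K_{s-1}}$ of dimension
$$
\mu e_s^{s-1}\ge2^{-s}K_{s-1}(2e_s)^{s-1}\ge\eta K_{s-1}(2e_s)^{s-1}\,.
$$
Thus $\om_a$ is rich, and the proposition follows.
\end{proof}

Next we show that a large set $B$ produces an annihilator of small order.

\begin{lemma}\label{l:construct}
Let $P(A_*,B)\subseteq\G\cup\{0\}$ and $|B|>rDm$. Let $T$, $M$ be positive integers, put $K=2^{r+1}T$, and suppose that $K\le M\le d$ and $TM>rD(d+m)$. Then there is an annihilator of type $(r,K,2DM)$.
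\end{lemma}

\begin{proof}
Put $N=d+m$, and let $G$, $S$ be as in Lemma \ref{l:span}. For $a\in A_*$ define
$$
U_a(x,y)=\sum_{l<m}\binom Nl P(a,y)^{m-l}\big(P(x,y)-P(a,y)\big)^l\,.
$$
This polynomial has degree at most $Dm$ in $y$. The difference $P(x,y)-P(a,y)$ is divisible by $x-a$, so by the binomial formula
$$
U_a(x,y)\equiv P(x,y)^NP(a,y)^{-d}\pmod{(x-a)^m}\,.
$$
If $b\in B$ and $l<m$, then $P(a,b)^{m-l}=P(a,b)^{N-l}$, because $P(a,b)\in\G\cup\{0\}$. Hence also
$$
U_a(x,b)\equiv P(x,b)^N\pmod{(x-a)^m}\,.
$$
Let $\ell_b(y)$, $b\in B$, be the Lagrange basis polynomials of the set $B$, and put
$$
R(\bx,y)=\sum_{b\in B}\ell_b(y)\,G(\bx,b)^N\,.
$$
For $\ba\in A_*^r$ the product $U_\ba=\prod_iU_{a_i}(x_i,y)$ has degree less than $|B|$ in $y$. Therefore
\begin{equation}\label{f:R}
R\equiv\sum_{b\in B}\ell_b(y)\,U_\ba(\bx,b)=U_\ba\equiv G^N\varphi_\ba\pmod{I_\ba}\,.
\end{equation}
Note that $R$ does not depend on $\ba$.

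Take any $\om\in\K$ for which $G(\bx,\om)$ is a nonzero polynomial. There are infinitely many such points, and by Lemma \ref{l:rich} it is enough to check that they are $(r,K,2DM)$--rich. All polynomials $(\partial^jR)(\bx,\om)$ belong to $S$. By Lemma \ref{l:span}, the tuples $(Q_j)\in\Pi_r(DM)^K$ such that
\begin{equation}\label{f:syzygy}
\sum_{j<K}Q_j(\bx)\,(\partial^jR)(\bx,\om)=0
\end{equation}
form a space of dimension at least
$$
K(DM)^r-T(2DM)^r=K(DM)^r/2=\eta K(2DM)^r\,.
$$
For such a tuple and $i<K$ put
$$
\widetilde Q_i=G(\bx,\om)^{K-N}\sum_{i\le j<K}\binom ji Q_j(\bx)\,(\partial^{j-i}G^N)(\bx,\om)\,.
$$
Each derivative $\partial^{j-i}G^N$ is divisible by $G^{N-K}$, and the quotient has degree at most $DK\le DM$ in each of $x_1,\dots,x_r$. Thus $\widetilde Q_i\in\Pi_r(2DM)$. By (\ref{f:R}), (\ref{f:syzygy}) and the Leibniz rule, whenever $G_\ba(\om)\neq0$ we have
$$
G(\bx,\om)^{N-K}\sum_{i<K}\widetilde Q_i\,\varphi_\ba^{(i)}(\om)\in I_\ba\,.
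$$
The first factor is invertible modulo $I_\ba$, since $G(\ba,\om)=G_\ba(\om)\neq0$. So $(\widetilde Q_i)$ is a relation at $\om$. The linear map $(Q_j)\mapsto(\widetilde Q_i)$ is triangular with diagonal entries $G(\bx,\om)^K$, and hence injective. Thus $\om$ is rich.
\end{proof}

Comparing the last two results, we obtain an explicit form of Theorem \ref{t:bound}.

\begin{corollary}\label{c:r}
Let $P(A,B)\subseteq\G\cup\{0\}$ and $|B|\ge D$. Then for every integer $r\ge1$ one has
\begin{equation}\label{f:r}
|A|\le(24\cdot4^rrD)^{13}\,|B|^{1/r}\left(1+\frac{d}{|B|^2}\right).
\end{equation}
\end{corollary}

\begin{proof}
The leading coefficient of $P$ with respect to $x$ has fewer than $D$ roots, so $P(x,b)$ is nonconstant for some $b\in B$. This gives the trivial bound $|A|\le D(d+1)\le2Dd$, which implies (\ref{f:r}) if $|B|<W^6$. There is also nothing to prove if $|A|<W^2$. So let $|A|\ge W^2$ and $|B|\ge W^6$. By symmetry we have $|B|\le2Dd$.

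Take $A_*$ from Lemma \ref{l:roots}. Then $n\ge|A|/(2D)\ge2W$. Choose
$$
T=\lfloor|B|/W^4\rfloor\,,\quad m=W^2T\,,\quad K=2^{r+1}T\,,\quad M=m+\lceil2rDd/T\rceil\,,\quad e=2DM\,.
$$
We have $T\ge W^2$ and $m\le|B|/W^2\le2Dd/W^2$. Hence $|B|>rDm$ and $TM>2rDd\ge rD(d+m)$. Since $2^{r+2}\le W$, we have $2WK\le m\le M\le e$. Further,
$$
M\le2m+\frac{2rDd}{T}\le\frac{6rDd}{W^2}\,,\qquad 2^re\le\frac{12\cdot2^rrD^2d}{W^2}\le\frac d2\,.
$$
In particular, $M\le d$ and $K+D\le2e\le d$. So all conditions of Lemma \ref{l:construct} and of Proposition \ref{p:descent} hold, and we obtain $nm\le2^{r+7}WDMK^{1/r}$. Using $K\le|B|$ and $mT\ge|B|^2/(4W^6)$, we conclude that
$$
|A|\le2Dn\le2^{r+8}WD^2|B|^{1/r}\left(2+\frac{2rDd}{mT}\right)\le2^{r+11}rD^3W^7\,|B|^{1/r}\left(1+\frac d{|B|^2}\right).
$$
It remains to note that $2^{r+11}rD^3\le W^3$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:bound}]
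Take $r=\lfloor\sqrt{\log|B|}\rfloor+1$ in (\ref{f:r}). Then $|B|^{1/r}\le2^{\sqrt{\log|B|}}$ and $(4^rr)^{13}\le2^{39r}$, and (\ref{f:bound}) follows. The last assertion is obtained by applying (\ref{f:bound}) to subsets of $A$ and $B$ of equal size.
\end{proof}

\begin{remark}
The factor $2^{40\sqrt{\log|B|}}$ in (\ref{f:bound}) cannot be replaced by $o(\log|B|)$. Let $p$ be large, $P=x+y$, and let $\G$ be the group of squares. Choose at random a set $A$ of $\lfloor\frac14\log p\rfloor$ elements. The expected size of $B=\{b~:~A+b\subseteq\G\}$ is at least $3^{-|A|}p\ge\sqrt p$.
\end{remark}

\begin{remark}\label{r:limit}
The argument stops at the exponent $1/3$ for the following reason. The operator $\partial^{rDm+1}\circ G^{d+m}$ kills every $\varphi_\ba$ modulo $I_\ba$ without any assumption on $A_*$. So Proposition \ref{p:descent} can be true only for orders $K=O_{r,D}(m)$. Lemma \ref{l:construct} needs $m<|B|$ and $Ke>d$, while the descent needs $e<|A|m$. Together these force $d\ll_{r,D}|A||B|^2$.
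\end{remark}

\section{The proof of Theorems \ref{t:main} and \ref{t:sharp}}

The assumptions on $P$ are symmetric in $x$ and $y$, so the roles of $A$ and $B$ in Corollary \ref{c:r} can be interchanged.

\begin{proof}[Proof of Theorem \ref{t:main}]
Suppose that $P(A,B)\subseteq\G$ and, without loss of generality, that $|A|\ge|B|>4(768D)^{26}$. Corollary \ref{c:r} with $r=2$ gives
$$
|A|\le(768D)^{13}|B|^{1/2}\left(1+\frac d{|B|^2}\right)<\frac{|B|}2+\frac d{2|B|}\le\frac{|A|}2+\frac d{2|B|}\,.
$$
Hence $|P(A,B)|\le|A||B|<d$, and $P(A,B)\neq\G$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:sharp}]
If $C(D)$ is large, then $k>D$, and so $P$ is not $\G$--special. By Theorem \ref{t:main} we have $|A|\ll_D1$, whence $|B|\ge d/|A|\gg_Dd$. The polynomials $P(a,y)$, $a\in A$, map $B$ into $\G$. In particular they are nonzero, and they are not all constant because $d>|A|$. If two of them were multiplicatively independent modulo constants, then Theorem \ref{t:CZ} would give
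$$
d\ll_D|B|\ll_Dd^{2/3}+d^2/p\,,
$$
which is false for large $C(D)$. So the vectors of exponents in the factorizations of these polynomials are all nonnegative integer multiples of one primitive vector. In other words, there is a nonconstant polynomial $h(y)$ such that
\begin{equation}\label{f:powers}
P(a,y)=c_a\,h(y)^{j_a}\,,\qquad a\in A\,,
\end{equation}
with some constants $c_a$ and integers $j_a\ge0$. This is the first assertion.

To prove the second one, we can assume that $|A|>\deg_xP$. Then (\ref{f:powers}) and Lagrange interpolation in $x$ give $P=\sum_jf_j(x)h(y)^j$, where $\deg f_j\le\deg_xP$. Since $P$ is not of the form $f(x)g(y)$, there are $i\neq j$ such that $f_i$ and $f_j$ are nonzero. The powers of $h$ are linearly independent, so by (\ref{f:powers}) every $a\in A$ is a root of $f_if_j$. Therefore $|A|\le2\deg_xP$.
\end{proof}

\begin{remark}\label{r:example}
The bound in Theorem \ref{t:sharp} is attained. Let $2\delta$ divide $p-1$, and put
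$$
P(x,y)=\frac{1+x^\delta}2+\frac{1-x^\delta}2\,y\,,\qquad A=\{a\in\F_p~:~a^{2\delta}=1\}\,,\qquad B=\G\,.
$$
For $a\in A$ the polynomial $P(a,y)$ equals either $1$ or $y$, and both cases occur. Thus $\G=P(A,B)$ for every subgroup $\G$, while $|A|=2\deg_xP$ and $P$ is not of the form $f(x)g(y)$. For subgroups of bounded index we have not determined the optimal threshold, and we made no attempt to optimize the exponent $26$ in Theorem \ref{t:main}.
\end{remark}

\end{document}
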